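# Disorder universality for spin glass dynamics on all time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the Glauber dynamics of the Ising $p$-spin glass depends on the law of its couplings. At low temperature, activated aging and equilibration take times exponential in the number $N$ of spins. Existing universality theorems for the law of spin glass dynamics concern bounded times or the critical Sherrington–Kirkpatrick model, and direct perturbation bounds deteriorate with time.

We prove universality with errors independent of time, at every positive temperature. For each $p\ge3$, finitely many matching moments make the disorder-averaged finite-dimensional distributions agree asymptotically in total variation, from every deterministic initial state. Two moments suffice when $p\ge7$, and $\pm1$ couplings are covered when $p\ge5$. In particular, the arcsine aging law on exponential time scales extends to non-Gaussian couplings. For every $p\ge2$, we also prove a four moment theorem for the stationary dynamics, and show that two moments determine the exponential order of the mixing time. The main tool is a time-independent bound for reversible semigroups with complex rates, which requires no spectral gap.

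## 1. Introduction

This paper asks whether the long-time behaviour of a mean-field spin glass depends on more than a few moments of its disorder. The rigorous theory of aging and of the limiting dynamical equations was built on Gaussian calculus [3, 4]. The answer therefore decides whether that theory describes other standard models, such as those with $\pm1$ couplings.

We work on $\Sigma_N=\{-1,1\}^N$ with the Hamiltonian
$$
H(\sigma)=H_0(\sigma)+a\sum_{\alpha\in\{1,\dots,N\}^p}J_\alpha\sigma_\alpha,\qquad a=\beta N^{-(p-1)/2}.\tag{1.1}
$$
Here $\sigma_\alpha=\sigma_{i_1}\cdots\sigma_{i_p}$ for $\alpha=(i_1,\dots,i_p)$, the couplings $J_\alpha$ are independent, and $H_0$ collects any further terms, such as an external field. The case $p=2$ is the Sherrington–Kirkpatrick (SK) model. The dynamics is the continuous-time chain with rates
$$
r(\sigma,\tau)=b(\sigma,\tau)\exp\{w(H(\sigma),H(\tau))-H(\sigma)\},\tag{1.2}
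$$
where $b$ and $w$ are symmetric. It is reversible for the Gibbs measure $\mu\propto e^H$. When $b$ is constant on single spin flips and zero otherwise, the choices $w(s,t)=-\log(e^{-s}+e^{-t})$, $w(s,t)=\min(s,t)$ and $w=0$ give the heat-bath, Metropolis and random hopping dynamics.

Static universality is well understood. See Carmona and Hu [6] and Chatterjee [7] for the free energy, and Auffinger and Chen [2] for Gibbs averages. For dynamics, Dembo, Lubetzky and Zeitouni [10] treated Langevin equations with asymmetric couplings, and Arnese and Hu [1] obtained rates. Dembo and Gheissari [9] allowed symmetric couplings, including the soft spherical SK model. These three works fix the time horizon as $N\to\infty$.

Less is known on longer scales. Two recent preprints [14, 15] show that Gaussian and $\pm1$ couplings give the same scaling limits for the autocorrelations of the critical SK model at times of order $N^{2/3}$. Sellke [16] observes that his exponential lower bound on the low-temperature SK mixing time holds for general couplings. We know of no earlier result that compares the laws of the dynamics on exponential time scales, or the values of the mixing exponent.

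The obstruction appears as soon as one replaces the couplings one at a time. Suppose that $J$ and $\tilde J$ have $k-1$ matching moments. For the heat-bath chain, Duhamel's formula and Taylor expansion give
$$
|\mathbb EF(\sigma(t))-\mathbb EF(\tilde\sigma(t))|\le C\|F\|_\infty\,N^pa^k(1+t)^k .
$$
This is void beyond polynomial times. Time-uniform perturbation bounds such as [13] pay a factor of the mixing time instead, and that factor can be exponential in $N$.

We use reversibility in place of mixing. A reversible generator is sectorial on $L^q(\mu)$, with an angular margin of order $q^{-1/2}$ [12]. We show that this margin controls all derivatives of the semigroup with respect to a coupling, uniformly in time. Taking $q$ of order $N$ reaches every initial state, at a cost of only $\sqrt N$ per derivative.

Our contributions are as follows.

- **(a)** We prove a perturbation estimate for reversible semigroups with complex rates. Its constant is independent of time and of the spectral gap.
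- **(b)** We deduce universality of the dynamics at all times, out of equilibrium for $p\ge3$ and in equilibrium for $p\ge2$, under explicit moment conditions.
- **(c)** We prove that the exponential order of the relaxation and mixing times is universal under two matching moments, for every $p\ge2$.

## 2. Main results

We give the assumptions first, then the semigroup estimate, and then the universality theorems.

### 2.1 Preliminaries

Fix integers $p\ge2$ and $k\ge3$, and constants $\beta>0$ and $K\ge1$.

**Assumption 2.1.**

1. All entries of $J$ and $\tilde J$ are independent and centred, with $k$-th absolute moments at most $K$. Moreover $\mathbb EJ_\alpha^j=\mathbb E\tilde J_\alpha^j$ for all $\alpha$ and $j\le k-1$.
2. The function $H_0$ may be random. It is independent of $(J,\tilde J)$, and $\mathbb E\|H_0\|_\infty^k\le KN^k$.
3. The functions $b:\Sigma_N^2\to[0,\infty)$ and $w:\mathbb R^2\to\mathbb R$ are deterministic and symmetric, and $w$ is $K$-Lipschitz in each variable.

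A tilde marks objects built from $\tilde J$ with the same $H_0,b,w$. The constants $C,c$ depend only on $p,k,\beta,K$.

Given $H$, let $\sigma^1(\cdot),\sigma^2(\cdot),\dots$ be independent copies of the chain (1.2), called replicas, with initial law
$$
\rho(\sigma)\propto\rho_0(\sigma)e^{\theta H(\sigma)}.\tag{2.1}
$$
Here $\rho_0$ is any deterministic probability measure and $\theta\in[0,1]$. This includes a fixed configuration, a uniform start, a quench from a higher temperature, and equilibrium. The expectation $\mathbb E$ is over both the disorder and the dynamics.

We write $\|\cdot\|_q$ for the norm of complex $L^q(\mu)$ and for the corresponding operator norm. For a matrix, $\|M\|_\infty=\max_x\sum_y|M(x,y)|$.

### 2.2 Main result I: regularity of the transition semigroup

Let $L$ generate a chain on a finite set $S$, with rates $r$ that are reversible for a fully supported probability measure $\mu$. For $\xi:S\to\mathbb C$ and symmetric $\zeta:S^2\to\mathbb C$, put
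$$
L^{\xi,\zeta}g(x)=\sum_yr(x,y)e^{\zeta(x,y)-\xi(x)}\big(g(y)-g(x)\big),\qquad \Delta=\max\Big\{\max_x|\xi(x)|,\ \max_{x,y}|\zeta(x,y)|\Big\}.
$$

**Theorem 2.2 (Regularity uniformly in time).** *If $2\le q<\infty$ and $\Delta\le1/(2\sqrt q)$, then*
$$
\sup_{t\ge0}\big\|e^{tL^{\xi,\zeta}}-e^{tL}\big\|_q\le42\sqrt q\,\Delta.\tag{2.2}
$$
*If also $q\ge\log(1/\min\mu)$, then*
$$
\sup_{t\ge0}\big\|e^{tL^{\xi,\zeta}}-e^{tL}\big\|_\infty\le115\sqrt q\,\Delta.\tag{2.3}
$$

The order $\sqrt q$ in (2.3) cannot be improved. The walk on $\{0,\dots,n\}$ with rate $2$ to the right and rate $1$ to the left has $\log(1/\min\mu)\asymp n$. Started at $0$, its position at time $n/2$ has fluctuations of order $\sqrt n$. Multiplying all rates by $e^\Delta$ shifts that position by order $\Delta n$.

### 2.3 Main result II: universality on all time scales

Choose replica labels $\ell_1,\dots,\ell_m$ and deterministic times $t_1,\dots,t_m\ge0$, which may depend on $N$ in any way. Put $X_j=\sigma^{\ell_j}(t_j)$ and
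$$
\mathcal O=F(X_1,\dots,X_m)\exp\Big(i\sum_{j=1}^m\lambda_jH(X_j)\Big),
$$
where $F$ is deterministic, $|F|\le1$ and $\lambda_j\in[-1,1]$. The exponential factor lets us observe the energies along with the configurations.

**Theorem 2.3.** *Under Assumption 2.1, for every initial law (2.1),*
$$
|\mathbb E\mathcal O-\mathbb E\tilde{\mathcal O}|\le Cm\,N^{\frac pk-\frac{p-2}2}.\tag{2.4}
$$
*In particular, the right side bounds the total variation distance between the laws of $(X_j)_{j\le m}$ and $(\tilde X_j)_{j\le m}$.*

*If the chains start in equilibrium ($\rho_0$ uniform, $\theta=1$) and $F(x_1,\dots,x_m)=\prod_jg_j(x_j)$ with $|g_j|\le1$, then*
$$
|\mathbb E\mathcal O-\mathbb E\tilde{\mathcal O}|\le Cm\,N^{\frac pk-\frac{p-1}2}.\tag{2.5}
$$

For fixed $m$, the errors tend to zero with the following numbers $k-1$ of matching moments.

| $p$ | $2$ | $3$ | $4$ | $5,6$ | $\ge7$ |
|---|---|---|---|---|---|
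| any initial law (2.1) | not covered | 6 | 4 | 3 | 2 |
| equilibrium | 4 | 3 | 2 | 2 | 2 |

Every monomial in the overlaps $X_i\cdot X_j/N$ is an average of product observables. Thus (2.5) controls all joint moments of the multi-time overlaps. It uses the same numbers of matching moments as the static comparison in [2].

Repeating an observation on independent replicas produces the moments of its conditional expectation given $H$. The laws of quenched correlation functions are therefore universal too. Finite mixtures of $p$-spin terms are handled by replacing one term at a time and placing the others in $H_0$, which Lemma 3.1 permits.

The theorem gives no conclusion for the SK model started far from equilibrium. We also do not know whether the entries larger than $2$ in the table can be reduced.

As an application, recall the aging theorem of Ben Arous, Bovier and Černý [3, Theorem 1.2]. Let $p\ge3$, let $H_0=0$, and let the couplings be standard Gaussian. Start the chain at a fixed configuration, and let it jump from $\sigma$ to each neighbour at rate $N^{-1}e^{-H(\sigma)}$. There is a constant $z_p>0$ with the following property. For $0<\gamma<\min(\beta^2,z_p\beta)$, $\nu=\gamma/\beta^2$, $\varepsilon\in(0,1)$ and $s,t>0$,
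$$
\lim_{N\to\infty}\mathbb P\Big(\tfrac1N\,\sigma(te^{\gamma N})\cdot\sigma((t+s)e^{\gamma N})\ge1-\varepsilon\Big)=\frac{\sin\pi\nu}{\pi}\int_0^{t/(t+s)}x^{\nu-1}(1-x)^{-\nu}\,dx.\tag{2.6}
$$
Applying (2.4) with $m=2$ gives the following.

**Corollary 2.4.** *For $p\ge7$, the arcsine law (2.6) holds for i.i.d. couplings of any fixed law with mean zero, variance one and finite third absolute moment. For $p\in\{5,6\}$, it holds if in addition the third moment is zero and the fourth is finite. In particular, it holds for uniform $\pm1$ couplings whenever $p\ge5$.*

Our last theorem needs only two matching moments for every $p$. Let $t_{\rm rel}$ be the inverse spectral gap. Let $t_{\rm mix}$ be the worst-case time to reach total variation distance $1/4$ from $\mu$.

**Theorem 2.5.** *Let Assumption 2.1 hold, and let the graph $\{b>0\}$ on $\Sigma_N$ be connected. Put $\vartheta=\min\{\frac12,\frac{(p-1)(k-2)}{2k}\}$, so that $\vartheta\ge\frac16$. Then*
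$$
\mathbb E|\log t_{\rm rel}-\log\tilde t_{\rm rel}|+\mathbb E|\log t_{\rm mix}-\log\tilde t_{\rm mix}|\le CN^{1-\vartheta}.\tag{2.7}
$$

Section 3 proves a moment bound and a replacement estimate. Section 4 proves Theorem 2.2, and Section 5 proves Theorems 2.3 and 2.5. Two scalar lemmas are proved in Appendix A.

## 3. Moment and comparison estimates

A *hybrid Hamiltonian* is obtained from (1.1) by choosing, deterministically for each $\alpha$, one of $J_\alpha$, $\tilde J_\alpha$ and $0$ as the coupling.

### 3.1 A priori bound for the Hamiltonian

**Lemma 3.1.** *Every hybrid Hamiltonian $H'$ satisfies $\mathbb E\|H'\|_\infty^k\le CN^k$.*

*Proof.* Let $J'$ be its array of couplings, with Euclidean norm $|J'|$. Let $\epsilon_\alpha$ be independent uniform signs. Given $J'$, Hoeffding's inequality and a union bound yield
$$
\mathbb P_\epsilon\Big(\max_\sigma\Big|\sum_\alpha\epsilon_\alpha J'_\alpha\sigma_\alpha\Big|>s|J'|\Big)\le2^{N+1}e^{-s^2/2}.
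$$
By symmetrization, integration of this tail, and Jensen's inequality,
$$
\mathbb E\|H'-H_0\|_\infty^k\le Ca^kN^{k/2}\,\mathbb E|J'|^k\le Ca^kN^{k/2}N^{pk/2}\le CN^k.
$$
Assumption 2.1 bounds the contribution of $H_0$. ∎

### 3.2 A replacement estimate

For a real function $u$ on $\Sigma_N$ and a real symmetric function $v$ on $\Sigma_N^2$, *the chain $(u,v)$* has rates $b(\sigma,\tau)e^{v(\sigma,\tau)-u(\sigma)}$. It is reversible for $\mu_u\propto e^u$. If its generator is $L$, then the chain $(u+\xi,v+\zeta)$ has generator $L^{\xi,\zeta}$. With the notation $w[u](\sigma,\tau)=w(u(\sigma),u(\tau))$, the dynamics (1.2) is the chain $(H,w[H])$.

Let $A,B$ be positive continuous functions of $u$. Call a complex-valued function $\Phi(u,v)$ *$(A,B)$-regular* if the following hold at every real $(u,v)$.

- The map $(\xi,\zeta)\mapsto\Phi(u+\xi,v+\zeta)$ extends holomorphically to the polydisc $\{\Delta<1/B(u)\}$.
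- Both on this polydisc and for all real $(\xi,\zeta)$,
$$
|\Phi(u+\xi,v+\zeta)-\Phi(u,v)|\le A(u)\Delta.\tag{3.1}
$$

**Lemma 3.2.** *Let $g$ be defined on $\mathbb R\cup\{|z|<R\}$ and holomorphic in the disc. Suppose that $|g(z)-g(0)|\le\Lambda|z|$ throughout its domain. Then its Taylor polynomial $P$ of degree $k-1$ at $0$ satisfies*
$$
|g(s)-P(s)|\le k2^k\Lambda R^{1-k}|s|^k,\qquad s\in\mathbb R.
$$

The proof is in Appendix A.1. The next result is Lindeberg's replacement argument, as in [7], combined with a smoothing of $w$.

**Proposition 3.3.** *Let $\Phi$ be $(A,B)$-regular, with $\Phi(H,w[H])$ integrable. For every $\delta>0$,*
$$
\big|\mathbb E\Phi(H,w[H])-\mathbb E\Phi(\tilde H,w[\tilde H])\big|\le C\max_{H'}\mathbb E\Big[A(H')\Big\{\delta+N^pa^k\big(\delta^{-1}+B(H')\big)^{k-1}\Big\}\Big],
$$
*where the maximum is over hybrid Hamiltonians and is assumed finite. The moment bound on $H_0$ is not needed here.*

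*Proof.* **Smoothing.** Let $w_\delta=w*\gamma_\delta$, where $\gamma_\delta(z)=(2\pi\delta^2)^{-1}e^{-(z_1^2+z_2^2)/(2\delta^2)}$. Then $w_\delta$ is symmetric and entire on $\mathbb C^2$, and $|w_\delta-w|\le2K\delta$ on $\mathbb R^2$. We have $\partial_jw_\delta=(\partial_jw)*\gamma_\delta$ and $|\gamma_\delta(x+iy)|=\gamma_\delta(x)e^{|y|^2/(2\delta^2)}$. Hence
$$
|\partial_jw_\delta(z)|\le eK\qquad\text{when }|\operatorname{Im}z_1|,|\operatorname{Im}z_2|\le\delta.\tag{3.2}
$$
By (3.1), replacing $w$ by $w_\delta$ in the two expectations costs at most $2K\delta\,\mathbb E[A(H)+A(\tilde H)]$.

**Replacement.** Change the couplings from $J$ to $\tilde J$ in a fixed order. At the step for $\alpha$, let $u$ be the current hybrid Hamiltonian with coupling $\alpha$ set to zero. It is independent of $(J_\alpha,\tilde J_\alpha)$. Define
$$
u_z(\sigma)=u(\sigma)+za\sigma_\alpha,\qquad g(z)=\Phi(u_z,w_\delta[u_z]).
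$$
If $a|\operatorname{Im}z|\le\delta$, then (3.2) shows that the perturbation $\xi=u_z-u$, $\zeta=w_\delta[u_z]-w_\delta[u]$ has $\Delta\le6Ka|z|$. Lemma 3.2 therefore applies with
$$
\Lambda=6KaA(u),\qquad R^{-1}=6Ka\big(\delta^{-1}+B(u)\big).
$$
Given $u$, the variables $P(J_\alpha)$ and $P(\tilde J_\alpha)$ have the same mean. Consequently
$$
\big|\mathbb E[g(J_\alpha)-g(\tilde J_\alpha)\mid u]\big|\le Ca^kA(u)\big(\delta^{-1}+B(u)\big)^{k-1}.
$$
The differences are integrable, being at most $\Lambda(|J_\alpha|+|\tilde J_\alpha|)$ in modulus. Take expectations and sum over the $N^p$ steps. ∎

## 4. Regularity estimates for the semigroup

We return to the setting of Theorem 2.2. Put $\kappa=q^{-1/2}$ and $L'=L^{\xi,\zeta}$, and assume that $\Delta\le\kappa/2$.

### 4.1 Resolvent estimate

Let $\Psi(z)=\bar z|z|^{q-2}$. For $0\le\varphi<\pi/2$, let $\mathcal S(\varphi)$ be the closed convex cone $\{0\}\cup\{z:|\arg z|\le\varphi\}$. The following inequality is due to Liskevich and Perelmuter [12], and we recall its proof in Appendix A.2. Related inequalities underlie the $L^q$ theory of differential operators with complex coefficients [5, 8].

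**Lemma 4.1.** *For all $z_0,z_1\in\mathbb C$, the product $(z_1-z_0)(\Psi(z_1)-\Psi(z_0))$ lies in $\mathcal S(\pi/2-2\kappa)$.*

We will raise the resolvent to a power of order $q$, so its bound must have constant $1+O(1/q)$. To obtain this, we use the adapted norm
$$
\|g\|_*=\Big(\sum_x\mu(x)\,|e^{\xi(x)}|\,|g(x)|^q\Big)^{1/q}.
$$

**Lemma 4.2.** *If $\operatorname{Re}z>0$, then $z-L'$ is invertible and*
$$
\|(z-L')^{-1}\|_*\le\frac1{(1-1/q)(\operatorname{Re}z+\kappa|\operatorname{Im}z|)}.\tag{4.1}
$$

*Proof.* Let $g\ne0$ and $h=(z-L')g$. Multiply by $\mu e^\xi\Psi(g)$ and sum over $S$. Since $\mu(x)r(x,y)e^{\zeta(x,y)}$ is symmetric in $x,y$, we obtain
$$
zU+V=\sum_x\mu(x)e^{\xi(x)}h(x)\Psi(g(x)),\tag{4.2}
$$
where
$$
\begin{aligned}
U&=\sum_x\mu(x)e^{\xi(x)}|g(x)|^q,\\
V&=\frac12\sum_{x,y}\mu(x)r(x,y)e^{\zeta(x,y)}\big(g(x)-g(y)\big)\big(\Psi(g(x))-\Psi(g(y))\big).
\end{aligned}
$$
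The factors $e^\xi$ and $e^\zeta$ lie in $\mathcal S(\kappa/2)$. Hence $U\in\mathcal S(\kappa/2)$ and $|U|\ge\cos\kappa\,\|g\|_*^q$. By Lemma 4.1, $V\in\mathcal S(\pi/2-3\kappa/2)$.

It follows that $V/U\in\mathcal S(\pi/2-\kappa)$, so $\operatorname{Re}(e^{\pm i\kappa}V/U)\ge0$. Therefore
$$
|z+V/U|\ge\max_\pm\operatorname{Re}(e^{\pm i\kappa}z)\ge\cos\kappa\,(\operatorname{Re}z+\kappa|\operatorname{Im}z|),
$$
where we used $\tan\kappa\ge\kappa$. By Hölder's inequality, the right side of (4.2) has modulus at most $\|h\|_*\|g\|_*^{q-1}$. Thus
$$
\cos^2\kappa\,(\operatorname{Re}z+\kappa|\operatorname{Im}z|)\,\|g\|_*\le\|h\|_*.
$$
So $z-L'$ is injective, and hence invertible. Finally, $\cos^2\kappa\ge1-\kappa^2=1-1/q$. ∎

### 4.2 Long-time estimate

**Proposition 4.3.** *For all $t\ge0$, we have $\|e^{tL'}\|_q\le20$.*

*Proof.* Let $t>0$ and $n=\lceil q\rceil$. By Lemma 4.2, the spectrum of $L'$ lies in $\{\operatorname{Re}z\le0\}$. For every $s>0$, Laplace inversion gives
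$$
\frac{t^n}{n!}e^{tL'}=\frac1{2\pi}\int_{\mathbb R}e^{(s+iy)t}(s+iy-L')^{-n-1}\,dy.
$$
The integral converges absolutely by (4.1). Since $n+1\le2q$,
$$
(1-1/q)^{-n-1}\le(1-1/q)^{-2q}\le16.
$$
Also $\int_{\mathbb R}(s+\kappa|y|)^{-n-1}dy=2/(\kappa ns^n)$. Choose $s=n/t$ and use $n!\le e\sqrt n\,(n/e)^n$. Then
$$
\|e^{tL'}\|_*\le\frac{16}{\pi\kappa n}\,\frac{n!\,e^n}{n^n}\le\frac{16e}{\pi\kappa\sqrt n}\le\frac{16e}\pi<13.9.
$$
Passing from $\|\cdot\|_*$ to $\|\cdot\|_q$ multiplies an operator norm by at most $e^{2\Delta/q}\le\exp(2^{-3/2})<1.43$. ∎

### 4.3 Proof of Theorem 2.2

We may assume that $\Delta>0$. Fix $t$ and set $M(z)=e^{tL^{z\xi,z\zeta}}-e^{tL}$. This matrix function is entire and vanishes at $0$.

The operator $e^{tL}$ is a contraction on $L^q(\mu)$. By Proposition 4.3, $\|M(z)\|_q\le21$ on the disc $|z|\le\kappa/(2\Delta)$, which contains $1$. The Schwarz lemma gives $\|M(1)\|_q\le42\Delta/\kappa$, which is (2.2).

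If $q\ge\log(1/\min\mu)$, then $\|g\|_q\le\|g\|_\infty\le e\|g\|_q$ for every $g$. Since $42e<115$, (2.3) follows. ∎

## 5. Proofs of Theorems 2.3 and 2.5

Each proof constructs a regular function $\Phi$ and applies Proposition 3.3. Primes on matrices and measures denote their values at $(u+\xi,v+\zeta)$.

### 5.1 Finite-dimensional distributions

*Proof of Theorem 2.3.* Let $\Phi(u,v)$ be the expectation of $\mathcal O$ for the chain $(u,v)$, with $u$ in place of $H$ in both $\mathcal O$ and (2.1). Then $|\Phi|\le1$ at real arguments, and $\mathbb E\mathcal O=\mathbb E\Phi(H,w[H])$.

**Matrix representation.** Relabel so that the pairs $(\ell_j,t_j)$ are in lexicographic order. Let $L$ be the generator, let $\Pi(x,y)=\rho(y)$, and let $D_j$ be multiplication by $e^{i\lambda_ju}$. Define
$$
Q_j=\begin{cases}e^{(t_j-t_{j-1})L}D_j&\text{if }j>1\text{ and }\ell_j=\ell_{j-1},\\ \Pi e^{t_jL}D_j&\text{otherwise.}\end{cases}
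$$
By the Markov property and the independence of the replicas, for any $x_0$,
$$
\Phi(u,v)=\sum_{x_1,\dots,x_m}F(x_1,\dots,x_m)\prod_{j=1}^mQ_j(x_{j-1},x_j).\tag{5.1}
$$
The perturbed initial law is $\rho'=\rho e^{\theta\xi}/\rho(e^{\theta\xi})$. For $\Delta\le c$, its denominator is $1+O(\Delta)$ and does not vanish. Thus (5.1) extends holomorphically to $\{\Delta<c\}$. There we have the pointwise bounds
$$
|\rho'-\rho|\le C\Delta\rho,\qquad|e^{i\lambda_j(u+\xi)}-e^{i\lambda_ju}|\le C\Delta.\tag{5.2}
$$

**Proof of (2.4).** Set
$$
q=q(u)=2+N+2\|u\|_\infty.
$$
Since $\min\mu_u\ge2^{-N}e^{-2\|u\|_\infty}$, we have $q\ge\log(4/\min\mu_u)$. By (2.3) and (5.2), there is a constant $C_1$ such that
$$
\|Q_j\|_\infty\le1,\qquad\|Q_j'-Q_j\|_\infty\le C_1\sqrt q\,\Delta\qquad\text{whenever }C_1\sqrt q\,\Delta\le1.\tag{5.3}
$$
We take $C_1$ large enough that this range lies inside $\{\Delta<c\}$.

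Expand each $Q_j'$ in (5.1) as $Q_j+(Q_j'-Q_j)$. Take absolute values and sum successively over $x_m,\dots,x_1$. With $B(u)=C_1m\sqrt{q(u)}$, this gives
$$
|\Phi(u+\xi,v+\zeta)-\Phi(u,v)|\le(1+C_1\sqrt q\,\Delta)^m-1\le2B(u)\Delta\tag{5.4}
$$
whenever $B(u)\Delta\le1$. For real perturbations with $B(u)\Delta>1$, the left side is at most $2$, so the bound $2B(u)\Delta$ still holds. Hence $\Phi$ is $(2B,B)$-regular.

Apply Proposition 3.3 with $\delta=aN^{p/k}$, so that $N^pa^k=\delta^k$. By Lemma 3.1,
$$
|\mathbb E\mathcal O-\mathbb E\tilde{\mathcal O}|\le C\max_{H'}\mathbb E\big[B(H')\delta+(B(H')\delta)^k\big]\le C(\eta+\eta^k),
$$
where
$$
\eta=m\sqrt N\,\delta=\beta mN^{\frac pk-\frac{p-2}2}.
$$
The left side is also at most $2$. It is therefore at most $C\eta$, which proves (2.4).

**Proof of (2.5).** Now $\rho=\mu_u$. Let $G_j$ be multiplication by $g_j$. Formula (5.1) becomes the identity of constant functions
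$$
\Phi(u,v)\mathbf 1=Q_1G_1\cdots Q_mG_m\mathbf 1,
$$
and the same identity holds after perturbation.

The operators $\Pi$, $e^{tL}$, $D_j$ and $G_j$ are contractions on $L^2(\mu_u)$. By (5.2), $\|\Pi'-\Pi\|_2\le C\Delta$. Using (2.2) with $q=2$, we obtain (5.3) with $q=2$ and with $\|\cdot\|_2$ in place of $\|\cdot\|_\infty$.

Expanding the operator product gives (5.4) with $B=C_1m\sqrt2$. The rest of the argument applies with $\eta=m\delta$ and proves (2.5). ∎

### 5.2 Relaxation and mixing times

*Proof of Theorem 2.5.* We condition on $H_0$ until the last step. We approximate the top eigenvalue by the trace of a high power. This plays the role of the soft maximum used for ground states in [7].

**Approximation.** Let $W$ be the Euclidean space of real functions on $\Sigma_N$ with sum zero, and let $d_{\sigma\tau}=\mathbf 1_\sigma-\mathbf 1_\tau\in W$. In an orthonormal basis of $W$, define
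$$
\mathcal E=\sum_{\sigma,\tau}b(\sigma,\tau)e^{v(\sigma,\tau)}d_{\sigma\tau}d_{\sigma\tau}^{\mathsf T},\qquad
\mathcal V=\sum_{\sigma,\tau}\frac{e^{u(\sigma)+u(\tau)}}{\sum_xe^{u(x)}}\,d_{\sigma\tau}d_{\sigma\tau}^{\mathsf T}.
$$
Both matrices are positive definite, the first by connectedness. The ratio $g^{\mathsf T}\mathcal Vg/g^{\mathsf T}\mathcal Eg$ is the variance of $g$ divided by its Dirichlet form. Hence $t_{\rm rel}$ is the largest eigenvalue of $\mathcal E^{-1}\mathcal V$.

For an integer $n\ge1$, put
$$
\Phi_n(u,v)=\frac1n\log\operatorname{tr}\big[(\mathcal E^{-1}\mathcal V)^n\big].
$$
Since $\dim W<2^N$,
$$
0\le\Phi_n-\log t_{\rm rel}\le N/n.\tag{5.5}
$$

**Real perturbations.** A real perturbation multiplies the coefficients of $\mathcal E$ by factors in $[e^{-\Delta},e^\Delta]$, and those of $\mathcal V$ by factors in $[e^{-3\Delta},e^{3\Delta}]$. By the min–max principle, the logarithm of every ordered eigenvalue moves by at most $4\Delta$. So do $\Phi_n$ and $\log t_{\rm rel}$.

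**Complex perturbations.** Suppose that $M=\sum_jc_jd_jd_j^{\mathsf T}$ is positive definite, with $c_j\ge0$. If the complex numbers $\epsilon_j$ satisfy $|\epsilon_j|\le\epsilon$, then the Cauchy–Schwarz inequality gives
$$
\Big\|M^{-1/2}\Big(\sum_j\epsilon_jc_jd_jd_j^{\mathsf T}\Big)M^{-1/2}\Big\|_{\rm op}\le\epsilon.
$$
For $\Delta\le c$, each coefficient of $\mathcal E$ and $\mathcal V$ changes by a holomorphic factor $1+O(\Delta)$. Using a Neumann series for the inverse, we can write
$$
\mathcal V'=\mathcal V^{1/2}(I+Y)\mathcal V^{1/2},\qquad(\mathcal E')^{-1}=\mathcal E^{-1/2}(I+Z)\mathcal E^{-1/2},\qquad\|Y\|_{\rm op},\|Z\|_{\rm op}\le C\Delta.
$$
Set $G=\mathcal E^{-1/2}\mathcal V^{1/2}$. By cyclicity of the trace,
$$
\operatorname{tr}\big[((\mathcal E')^{-1}\mathcal V')^n\big]=\operatorname{tr}\big[\big((I+Z)G(I+Y)G^{\mathsf T}\big)^n\big].
$$
Expand the right side and apply Hölder's inequality for Schatten norms, with exponent $2n$ on each copy of $G$ or $G^{\mathsf T}$. A term with $j$ factors from $\{Y,Z\}$ has modulus at most
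$$
(C\Delta)^j\operatorname{tr}[(GG^{\mathsf T})^n]=(C\Delta)^j\operatorname{tr}[(\mathcal E^{-1}\mathcal V)^n].
$$
Therefore, for $\Delta\le c/n$,
$$
\left|\frac{\operatorname{tr}[((\mathcal E')^{-1}\mathcal V')^n]}{\operatorname{tr}[(\mathcal E^{-1}\mathcal V)^n]}-1\right|\le(1+C\Delta)^{2n}-1\le C'n\Delta\le\frac12.
$$
The principal logarithm of this ratio extends $\Phi_n$ holomorphically, with a change of at most $2C'\Delta$. Thus $\Phi_n$ is $(C,Cn)$-regular.

**Comparison.** Take $n=\lceil N^\vartheta\rceil$ and $\delta=1/n$. Note that
$$
N^pa^k=\beta^kN^{1-(p-1)(k-2)/2}\le\beta^kN^{1-k\vartheta}.
$$
Proposition 3.3 and (5.5) give
$$
\big|\mathbb E[\log t_{\rm rel}\mid H_0]-\mathbb E[\log\tilde t_{\rm rel}\mid H_0]\big|\le C\big(N/n+N^pa^kn^{k-1}\big)\le CN^{1-\vartheta}.
$$
By the estimate for real perturbations, $\Phi_n(H,w[H])$ and $\log t_{\rm rel}$ are $Ca$-Lipschitz in each coupling. This justifies the integrability used above. By the Efron–Stein inequality, it also gives
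$$
\operatorname{Var}(\log t_{\rm rel}\mid H_0)\le CN^pa^2\le CN,
$$
and likewise for $\tilde t_{\rm rel}$. Since $\vartheta\le1/2$, the bound for $t_{\rm rel}$ in (2.7) follows.

Finally, every irreducible reversible chain in continuous time satisfies
$$
t_{\rm rel}\log2\le t_{\rm mix}\le t_{\rm rel}\log(4/\min\mu);
$$
see [11, Chapter 20]. Hence $|\log t_{\rm mix}-\log t_{\rm rel}|\le\log q(H)$, with $q$ as in Section 5.1. By Lemma 3.1, the expectation of the right side is at most $C\log(N+1)$. The same holds for $\tilde H$, which completes the proof. ∎

## Appendix A. Auxiliary proofs

### A.1 Proof of Lemma 3.2

By Cauchy's estimates, the $j$-th Taylor coefficient of $g$ has modulus at most $\Lambda R^{1-j}$ for $j\ge1$. Put $x=|s|/R$. If $x\le1/2$, then
$$
|g(s)-P(s)|\le\Lambda R\sum_{j\ge k}x^j\le2\Lambda Rx^k.
$$
If $x>1/2$, then $x^j\le2^{k-1}x^k$ for $1\le j\le k-1$. Hence
$$
|g(s)-P(s)|\le|g(s)-g(0)|+|P(s)-g(0)|\le\Lambda R\Big(x+\sum_{j=1}^{k-1}x^j\Big)\le k2^{k-1}\Lambda Rx^k.\qquad∎
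$$

### A.2 Proof of Lemma 4.1

Put $d=z_1-z_0$ and $z_s=z_0+sd$. Since $q\ge2$, the map $\Psi$ is continuously differentiable on $\mathbb C\cong\mathbb R^2$. Where $z_s\ne0$, write $\bar z_sd/|z_s|=x+iy$. Differentiation gives
$$
d\cdot\partial_s\Psi(z_s)=|z_s|^{q-2}\big((q-1)x^2+y^2+i(q-2)xy\big).
$$
We have $(q-1)x^2+y^2\ge2\sqrt{q-1}\,|xy|$. The displayed number therefore lies in $\mathcal S(\varphi)$, where $\tan\varphi=(q-2)/(2\sqrt{q-1})$. For this angle,
$$
\sin\varphi=1-\frac2q=1-2\kappa^2\le\cos2\kappa,
$$
so $\varphi\le\pi/2-2\kappa$. Integrate over $s\in[0,1]$ and use that the sector is a closed convex cone. ∎
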